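\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\lm}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\av}{\operatorname{av}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Cubic NLS on $\R^2\times\T$]{On scattering for the cubic defocusing nonlinear Schr\"odinger equation on $\R^2\times\T$ in $H^s$, $s>1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

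\begin{abstract}
We prove that the cubic defocusing nonlinear Schr\"odinger equation on $\R^2\times\T$ is globally wellposed and scatters in $H^s$ for every $s>1/2$. This is the whole range above the scaling exponent. We first bound solutions of the resonant Schr\"odinger system in terms of their mass alone, and deduce an $L^4$ estimate on the waveguide. We then control the high frequencies for all time, using a linear flow that contains the average of $|u|^2$ over the circle as a potential.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article concerns the Cauchy problem on $\X=\R^2_x\times\T_y$, $\T=\R/2\pi\Z$:
\begin{equation}\label{nls}
i\p_tu+\Delta u=F(u):=|u|^2u,\qquad u(0)=u_0\in H^s(\X).
\end{equation}
Smooth solutions conserve the mass $\|u\|_2^2$ and the energy $\mathcal E(u)=\int|\nabla u|^2+\frac12|u|^4$. At short distances $\X$ looks like $\R^3$, where the equation is critical in $\dot H^{1/2}$. At long distances it looks like $\R^2$, where the equation is critical in $L^2$. One therefore expects global existence and scattering for all $s>1/2$.

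Tzvetkov and Visciglia \cite{TV,TV2} proved scattering on product spaces for small data, and for large $H^1$ data when the power lies strictly between the mass-critical and energy-critical ones. Hani and Pausader \cite{HP} showed that at the mass-critical power the large scales are governed by a resonant system. For \eqref{nls} this is
\begin{equation}\label{res}
i\p_tu_j+\Delta_{\R^2}u_j=G(u)_j:=\Big(2\sum_{k\in\Z}|u_k|^2-|u_j|^2\Big)u_j,\qquad j\in\Z.
\end{equation}
Yang and Zhao \cite{YZ} extended Dodson's theorem \cite{D} to \eqref{res} for data in $L^2_xh^1$. With this input, Cheng, Guo, Yang and Zhao \cite{CGYZ} proved scattering for \eqref{nls} in $H^1$. Below $H^1$, Zhao and Zheng \cite{ZZ} obtained global wellposedness for $s>5/6$, and we know of no large data scattering result. On $\R^3$, scattering was proved for $s>4/5$ in \cite{I1}, and after several improvements Su and Zhao \cite{SZ} recently reached $s>1/2$.

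\begin{center}
\begin{tabular}{|c|c|c|}\hline
Space & Global wellposedness & Scattering\\\hline
$\R^3$ & $s>1/2$ \cite{SZ} & $s>1/2$ \cite{SZ}\\\hline
$\R^2\times\T$, earlier work & $s>5/6$ \cite{ZZ} & $s\ge1$ \cite{CGYZ}\\\hline
$\R^2\times\T$, this article & $s>1/2$ & $s>1/2$\\\hline
\end{tabular}
\end{center}

\begin{theorem}[Scattering in $H^s(\R^2\times\T)$]\label{main}
Let $s>1/2$. Then \eqref{nls} is globally wellposed in $H^s(\X)$, with uniqueness in the class of Lemma \ref{lwp}. The solution satisfies
\[
\|u\|_{L^\infty(\R;H^s)}+\|u\|_{L^4(\R\times\X)}\le C(s,\|u_0\|_{H^s}),
\]
and there are $u^\pm\in H^s(\X)$ with $\|u(t)-e^{it\Delta}u^\pm\|_{H^s}\to0$ as $t\to\pm\infty$.
\end{theorem}

The proof needs a version of the theorem of \cite{YZ} with no weight in $j$.

\begin{theorem}[Resonant system in $L^2\ell^2$]\label{thres}
For every $m>0$, each solution of \eqref{res} with $\|u(0)\|^2_{L^2(\R^2;\ell^2)}\le m$ is global and satisfies $\|u\|_{L^4(\R\times\R^2;\ell^2)}\le S(m)<\infty$.
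\end{theorem}

To prove Theorem \ref{main} we bound the energy of the frequencies below $N$, which starts at size $E\sim N^{2-2s}\ll N$. In $\R^3$ a wave of frequency $N$ leaves the low frequencies behind. On $\X$ a wave that travels mainly in $y$ keeps returning. It feels twice the $y$-average of $|u|^2$ as a potential, and this potential is not small. The Morawetz estimate allows the wave to stay trapped for about $E^{1/2}$ nonlinear periods, a loss that we cannot afford near $s=1/2$. We therefore put the averaged potential into the linear flow and prove Morawetz estimates for that flow. The remaining interactions turn out to be small on the whole time axis.

Several ideas are borrowed. The interaction identities are those of Planchon and Vega \cite{PV} (see also \cite{CGT}), and we use them with forcing terms as Ifrim and Tataru do \cite{IT}. Pairing high frequency mass with low frequency energy through a band-limited weight (Proposition \ref{newbil}), and closing by an induction on frequency, are due to Su and Zhao \cite{SZ}. Lemma \ref{approx} adapts the large-scale approximation of \cite{HP,CGYZ}. The proof of Theorem \ref{thres} combines the frequency localization of \cite{I2} with the long-time estimates of \cite{D}. It is close in spirit to Wang's recent proof of Dodson's theorem \cite{W}, which he extends to Hamiltonian systems. We give it in full because we need a bound that is uniform in infinitely many components.

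\begin{remark}
Theorem \ref{main} does not include $s=1/2$. Our argument uses the gap between $E$ and $N$ throughout, and the endpoint is left open on $\R^3$ as well \cite{SZ}.
\end{remark}

Section \ref{s2} contains the local theory and the interaction identities. Section \ref{s3} proves Theorem \ref{thres}, and Section \ref{s4} derives the $L^4$ estimate. Sections \ref{s5} and \ref{s6} give the linear and nonlinear estimates for high frequencies, and Section \ref{s7} concludes.

\subsection{Notation and preliminaries}
We write $z=(x,y)$, $\zeta=(\xi,k)$ for the dual variable, and $\Box=i\p_t+\Delta$. The \emph{frequency} is $\max(|\xi|,|k|)$. Fix an even smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Let $P^x_{\le L}$ and $P^y_{\le L}$ have symbols $\chi(|\xi|/L)$ and $\chi(k/L)$. Put $P_{\le L}=P^x_{\le L}P^y_{\le L}$ and $P_{>L}=1-P_{\le L}$. For dyadic $M\ge2$ put $P_M=P_{\le M}-P_{\le M/2}$, with $P_1=P_{\le1}$ and $u_M=P_Mu$. The operators $P^x_{>L}$ and $P^y_M$ are defined likewise. We set $\rho_f=\int|f|^2dy$, and $\av$ is the average in $y$. Integrals without limits run over the current time interval and all space variables, unless time is fixed.

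Let $\tau_hf=f(\cdot-h)$. A \emph{copy} of $f$ is its spatial convolution with a time-independent measure of total variation $O(1)$. Smooth projections give copies, and $L^{-1}\nabla f$ is a copy of $f$ if $f$ has frequency $O(L)$. Our estimates for products are uniform under translations of the factors. Hence they hold for copies, and we often omit $\tau_h$.

For a unitary flow $W(t)$ on $L^2(\X)$, a \emph{$W$-wave} is a function $W(t)f$ with $\|f\|_2=1$; it is \emph{free} if $W(t)=e^{it\Delta}$. The spaces $U^p_W$ and $V^2_W$ consist of the $\psi$ with $W^{-1}\psi$ in $U^p$ or $V^2$, and we use the subscript $\Delta$ for the free flow. We use these standard facts \cite{HHK}.
\begin{enumerate}
\item[(V1)] $U^2\subset V^2\subset U^4$, and an $L^p_t$ estimate for waves extends to $U^p_W$.
\item[(V2)] A linear estimate with constant $C_2$ on $U^2_W$ and $C_4\ge C_2$ on $U^4_W$ holds on $V^2_W$ with constant $O(C_2\log(2C_4/C_2))$.
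\item[(V3)] The Duhamel integral of $f$ has $V^2_W$ norm $\ls\sup\{|\int f\bar\psi|:\|\psi\|_{U^2_W}\le1\}$.
\item[(V4)] Mollifying $W^{-1}\psi$ at time scale $1/\lm$ gives $\psi=\psi^\flat+\psi^\sharp$ with
\[
\|\psi^\flat\|_{V^2_W}+\lm^{1/2}\|\psi^\sharp\|_{L^2_{t,z}}+\lm^{-1/2}\|\p_t(W^{-1}\psi^\flat)\|_{L^2_{t,z}}\ls\|\psi\|_{V^2_W}.
\]
\end{enumerate}

\section{Local wellposedness and interaction identities}\label{s2}
This section collects the tools used in the rest of the article.

\subsection{Local theory}
\begin{lemma}[Strichartz estimate]\label{str}
If the $x$-frequencies of $f$ lie in a square of side $L\ge1$, then $\|e^{it\Delta}f\|_{L^4(\R\times\X)}\ls L^{1/4}\|f\|_2$. If $g$ has $x$-frequency $O(L)$, then
\begin{equation}\label{crude}
\|\psi g\|_{L^2}\ls L^{1/4}\|\psi\|_{U^4_\Delta}\|g\|_{L^4}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Plancherel and Cauchy--Schwarz to $(e^{it\Delta}f)^2$. It suffices to bound
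\[
\sum_k\int_{|\xi-\xi_0|\ls L}\delta\big(c-|\xi-\xi_0|^2-(k-k_0)^2\big)\,d\xi
\]
by $O(L)$. Each $k$ contributes $O(1)$, and $(k-k_0)^2$ must lie in an interval of length $O(L^2)$. For \eqref{crude}, split $\psi$ into squares $Q$ of side $L$. The products $\psi_Qg$ are almost orthogonal, and $\|(\sum|\psi_Q|^2)^{1/2}\|_{L^4}\ls L^{1/4}\|\psi\|_{U^4_\Delta}$ by Minkowski and (V1).
\end{proof}

By \cite{CK}, for $L=1$ the Duhamel operator also maps $L^{4/3}$ to $L^4$. On an interval $I$ put
\[
Z(u;I)=\sum_LL^{1/4}\|u_L\|_{L^4},\qquad \|u\|_{Y^s}^2=\sum_MM^{2s}\|u_M\|_{V^2_\Delta}^2 .
\]
Then $\|\psi u\|_{L^2}\ls Z\|\psi\|_{V^2_\Delta}$. Since $P_MF(P_{\le M/16}u)=0$ for $M\geq16$, (V3) shows that solutions obey
\begin{gather}
\|u_M\|_{V^2_\Delta}\ls\|u_M(t_0)\|_2+Z^2\sum_{M'\ge M/8}\|u_{M'}\|_{V^2_\Delta},\label{loc}\\
Z\ls\Lambda^{1/4}\|u\|_{L^4}+\sum_{L>\Lambda}L^{1/2}\|u_L\|_{V^2_\Delta}\qquad(\Lambda\ge1).\label{Zb}
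\end{gather}
The same argument estimates differences, and Bernstein's inequality gives $Z\ls(\Lambda|I|^{1/4}+\Lambda^{1/2-s})\|u\|_{Y^s}$. The contraction principle now yields the following.

\begin{lemma}[Local wellposedness]\label{lwp}
For $s>1/2$, \eqref{nls} has a unique solution in $C_tH^s\cap Y^s$ on an interval whose length depends only on $\|u_0\|_{H^s}$. It depends continuously on $u_0$, and higher regularity persists. If $Z(u;I)$ is small in terms of $s'>0$, then $\|u\|_{Y^{s'}(I)}\ls\|u(t_0)\|_{H^{s'}}$.
\end{lemma}

\subsection{Interaction identities}
Let $(x_1,x_2)$ be any orthonormal coordinates in $\R^2$. Regard $f(t,x_1,\cdot)$ as a vector in $L^2(\R\times\T)$, or in $L^2(\R;\ell^2)$ for \eqref{res}. Put $r_f=\|f\|^2$ and $j_f=2\im\langle\p_1f,f\rangle$, and form $f\otimes\bar g$ at equal $t$ and $x_1$. Suppose that $\Box f=V_ff+e_f$ with $V_f$ a real potential, and likewise for $g$. Let $b\ge0$ have integral one, and let $a(x_1)=\int_{-\infty}^{x_1}b$. The local conservation laws give \cite{PV}
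\begin{align}
\frac d{dt}\iint a(x_1-x_1')r_fr_g&=2\int b(h)\im\langle\p_1(f\otimes\tau_h\bar g),f\otimes\tau_h\bar g\rangle\,dh+\mathcal I_f+\mathcal I_g,\label{id1}\\
\frac d{dt}\iint a(x_1-x_1')(j_fr_g-r_fj_g)&=4\int b(h)\|\p_1(f\otimes\tau_h\bar g)\|_2^2\,dh+\mathcal J_f+\mathcal J_g.\label{id2}
\end{align}
Here $\mathcal I_f=2\int(a*r_g)\im(\bar fe_f)$ and
\[
\mathcal J_f=2\int(a*r_g)\big(-|f|^2\p_1V_f+\re(\bar e_f\p_1f-\bar f\p_1e_f)\big)-2\int(a*j_g)\im(\bar fe_f),
\]
and $\mathcal I_g,\mathcal J_g$ are the symmetric terms. If $V_ff=F(f)$, the potential contributes $\int(b*r_g)|f|^4\ge0$. If $V_ff=G(f)$, its contribution is again nonnegative.

The operator $\p_1(f\otimes\bar f)$ has rank at most two and trace $\p_1r_f$. By the Fourier slice theorem, it follows that
\begin{equation}\label{radon}
\|\p_1r_f\|_2\ls\|\p_1(f\otimes\bar f)\|_2,\qquad\|\rho_f\|_{\dot H^{1/2}}^2\ls\int_{S^1}\|\p_1(f\otimes\bar f)\|_2^2\,d\omega,
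\end{equation}
where $\omega$ is the direction of $x_1$. We also recall that bounded functions of $x_1$ with bounded variation are multipliers on $H^{s'}$ for $0\le s'<1/2$.

A function is \emph{narrow at scale $L$} if its frequency is at most $L/1000$. Whenever a narrow $b$ is needed we take $b=Lg_0(L(\cdot-h_0))^2$, where $g_0$ is a fixed real band-limited Schwartz function with $g_0(0)\neq0$, and $h_0$ is arbitrary. Suppose that $f$ or $g$ has $x$-frequency $O(L)$. It is then reproduced by convolution at scale $1/L$. So a bound for the $b$-average of the squared norms above, uniform in $h_0$, gives the same bound for each fixed $h$.

\begin{lemma}[Two high factors]\label{two}
Let $u_-=P_{\le L/128}u$, $u_+=u-u_-$ and $\RR=P_{\le L}F(u)-F(P_{\le L}u)$. Then $\RR=\RR_1+\RR_2$, where $\RR_1$ is linear in $u_+$ and has no frequency below $L/2$, and each term of $\RR_2$ contains two factors $u_+$ or more. The same holds with $G$ in place of $F$.
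\end{lemma}
\begin{proof}
Expand in $u_\pm$. The terms without $u_+$ cancel. In the linear terms, output frequencies below $L/2$ only involve frequencies of $u_+$ below $L$, where $P_{\le L}=1$.
\end{proof}

So $\RR$, paired with a narrow weight times copies of $P_{\le L}u$ (at most three), is a sum of terms with two copies of $u_+$.

\section{Scattering of the resonant system}\label{s3}
In this section we prove Theorem \ref{thres}. Functions on $\R^2$ take values in $\ell^2$, and all frequencies $\lm>0$ are allowed. Since $G$ is a bounded cubic map on $\ell^2$, the local theory is the same as for the scalar equation.

Put $\|f\|_*=\|f\|_{L^\infty L^2}+\|\Box f\|_{L^{4/3}}$. If $f$ has spectrum in $B(\xi,r)$ and $g$ has spectrum outside $B(\xi,Rr)$, then
\begin{equation}\label{bil}
\big\||f||g|\big\|_{L^2}\ls R^{-1/2}\|f\|_*\|g\|_*.
\end{equation}
This is the scalar estimate of \cite{B}, in the inhomogeneous form of \cite{V}, summed over components by Minkowski's inequality. We also use the usual stability statement. If $\|v\|_{L^4}\le L$ and $v$ satisfies the integral form of \eqref{res} up to an error that is sufficiently small in $L^4$, then the solution with the same data exists and is close to $v$ in $L^4$.

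Let $S(m)$ be the best bound for mass at most $m$, and suppose that $m_*=\sup\{m:S(m)<\infty\}$ is finite. Then $m_*>0$, and $S(m_*)=\infty$ by stability. Constants may depend on $m_*$.

\begin{lemma}[Frequency localization]\label{floc}
For each small $\eta>0$ there are $R,L$ with the following property. If $u$ has mass at most $m_*$, $\|u\|_{L^4(I)}\ge L$ and $t\in I$, then $\hat u(t)$ cannot have mass at least $\eta$ both inside a ball $B(\xi,r)$ and outside $B(\xi,Rr)$.
\end{lemma}
\begin{proof}
Suppose that it does. Take $L=2S(m_*-\eta)+3$, shrink $I$ around $t$ so that $\|u\|_{L^4}=L$, and make $\xi=0$ by a Galilean transform. The Strichartz and Littlewood--Paley inequalities give $\sum_\lm\|P_\lm u\|_*^2\ls_L1$. So, given $\ep>0$ and $R$ large, there is $\lm\in[r,Rr/2]$ with $\|(P_{\le\lm/\ep}-P_{\le\ep\lm})u\|_*\le\ep$.

Put $v=P_{\le\lm}u$ and $w=u-v$, and let $o(1)$ refer to $\ep\to0$. By \eqref{bil}, $\||v||w|\|_{L^2}=o(1)$. Hence $G(u)-G(v)-G(w)$ is $o(1)$ in $L^{4/3}$, and so is $P_{>\lm}G(v)$. The Duhamel integral of $P_{\le\lm}G(w)$ is $o(1)$ in $L^4$. Indeed, by duality we pair $G(w)$ with a function $\psi$ of frequency $O(\lm)$ with $\|\psi\|_*\ls1$, and we apply \eqref{bil} to $|\psi||w|$. Thus $v$ and $w$ are approximate solutions. Each has mass at most $m_*-\eta$ at time $t$, so stability gives $L\le2S(m_*-\eta)+2$, which is false.
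\end{proof}

Fix a small $\eta_0>0$. Take solutions of mass at most $m_*$ with $\|u\|_{L^4(I)}^4=n\eta_0^4$, where $n\to\infty$; their mass is eventually at least $m_*/2$. Let $N(t)$ be the least dyadic radius of a ball $B(\xi(t),N(t))$ carrying half the mass of $\hat u(t)$. By Lemma \ref{floc}, for each $\eta>0$ there is $R$ such that for large $n$
\begin{equation}\label{ap}
\hat u(t)\text{ has mass}\le\eta^2\text{ outside }B(\xi(t),RN(t))\text{ and in every ball of radius }N(t)/R.
\end{equation}
Split $I$ into $n$ \emph{cells} $I_i$ on which $\|u\|_{L^4}=\eta_0$. On a cell, $u$ differs from a free solution $v$ by $O(\eta_0^3)$ in $L^\infty L^2\cap L^4$. Hence $N(t)$ is comparable to a constant $N_i$ there, and $\xi(t)$ varies by $O(N_i)$.

Decompose $v$ into frequency squares $Q$ of side $r$ and mass $m_Q$. By \eqref{bil},
\[
\|P_{\le r}|v|^2\|_{L^2}^2\ls\Big\|\sum|v_Q|^2\Big\|_{L^2}^2\ls\sum m_Qm_{Q'}\big(1+\operatorname{dist}(Q,Q')/r\big)^{-1}.
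\]
By \eqref{ap} this is much less than $\eta_0^4$ when $r=cN_i$ with $c$ small. Therefore
\begin{equation}\label{lower}
\big\||w|^2\big\|^2_{L^2(I_i;\dot H^{1/2})}\gtrsim N_i\qquad\text{whenever }\|w-u\|_{L^4(I_i)}\ll\eta_0.
\end{equation}

For an interval $I'$ made of cells, let $K(I')=\sum_{I_i\subset I'}N_i$. After a Galilean transform that makes $\xi(t)=0$ at any chosen time of $I'$, we have $|\xi(t)|+N(t)\ls K(I')$ on $I'$. On $I'$ define
\[
Y(v)=\sup_h\big\||v||\tau_hu|\big\|_{L^2},\qquad\Gamma(\lm)=\|P_{>\lm}u\|_{L^\infty L^2\cap L^4}+Y(P_{>\lm}u).
\]
Let $w=P_{\le\lm}u$ and $\RR=\Box w-G(w)$. Let $\tilde w$ be a copy of $w$, and let $|A|\le1$ be narrow at scale $\lm$. Lemma \ref{two} and $\|w\|_\infty\ls\lm$ give
\begin{equation}\label{err}
\Big|\int A\langle\RR,\tilde w\rangle\Big|+\lm^{-2}\Big|\int\langle\RR,G(w)\rangle\Big|\ls\Gamma(\lm/128)^2 .
\end{equation}

\begin{lemma}\label{rec}
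If $\ep$ is small and $\Gamma(\ep\lm/128)\le\ep$, then for each $t\in I'$
\[
\Gamma(\lm)\ls\|P_{>\lm}u(t)\|_2+\ep^{1/2}\Gamma(\lm/8).
\]
\end{lemma}
\begin{proof}
Let $v$ have frequency at least $\lm/2$, and put $\Phi=\sup_h\int|\tau_h\Box v||v|$. Split $v$ into $O(1)$ pieces $v'$ for each dyadic $\lm'\gtrsim\lm$, each having $\xi_1\sim\lm'$ in suitable coordinates. With $w=P_{\le\ep\lm}u$, the $x_1$-frequencies of $v'\otimes\bar w$ are positive and of size $\lm'$. So \eqref{id1}, with $b$ narrow at scale $\ep\lm$, and \eqref{err} give
\[
\lm'\|v'\otimes\bar w\|_{L^2}^2\ls\|v\|_{L^\infty L^2}^2+\Phi.
\]
Apply Bernstein's inequality to $w$ in $x_2$, sum over the pieces, and put $u-w$ in $L^4$. This gives
\begin{equation}\label{Y}
Y(v)\ls\ep^{1/2}\big(\|v\|_{L^\infty L^2}+\Phi^{1/2}\big)+\ep\|v\|_{L^4}.
\end{equation}
In particular $Y(\psi)\ls\ep^{1/2}\|\psi\|_*$ for $\psi$ of frequency at least $\lm/2$.

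Now let $v=P_{>\lm}u$. Then $\Box v=P_{>\lm}(G(u)-G(P_{\le\lm/8}u))$, so $\int|\tau_h\Box v||\psi|\ls\Gamma(\lm/8)Y(\psi)$ for every $\psi$. Duality gives $\|v\|_{L^\infty L^2\cap L^4}\ls\|v(t)\|_2+\ep^{1/2}\Gamma(\lm/8)$. Insert this and $\Phi\ls\Gamma(\lm/8)Y(v)$ into \eqref{Y}.
\end{proof}

\begin{lemma}[Long-time estimate]\label{long}
There is $C_1$ such that for each small $\eta$ there is $\kappa>0$ with $\Gamma(K(I')/\kappa)\le C_1\eta$ for all $I'$, once $n$ is large.
\end{lemma}
\begin{proof}
On a single cell, Strichartz estimates give $\Gamma\ls1$ and
$\Gamma(\lm)\ls\|P_{>\lm}u\|_{L^\infty L^2}+\eta_0^2\Gamma(\lm/8)$. Iterating and using \eqref{ap}, we get $\Gamma(\lm)\ls\eta$ there for $\lm\ge C(\eta)\sup(|\xi(t)|+N(t))$.

We induct on the number of cells. Let $\lm=K(I')/\kappa$ and $D\in\{8,128/\ep\}$. Cut $I'$ into $O(D)$ intervals $I''$, each of which is one cell or has $K(I'')\le K(I')/(8D)$. Their frequency centers are $O(\kappa\lm)$. For small $\kappa$, the single cell bound and the induction hypothesis give $\Gamma(\lm/D)\ls DC_1\eta$ on $I'$. If $\eta$ is small in terms of $\ep$ and $C_1$, Lemma \ref{rec} applies and gives $\Gamma(\lm)\le C\eta+C\ep^{1/2}C_1\eta$. We fix $\ep$ small and $C_1$ large to close the induction.
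\end{proof}

\begin{proof}[Proof of Theorem \ref{thres}]
Choose $t_0$ in a cell with least $N_i$, and make $\xi(t_0)=0$. Let $I'$ run from this cell to the end of $I$ that is more cells away. With $K=K(I')$ we have $K/N(t_0)\to\infty$. So $\|P_{>cK}u(t_0)\|_2\to0$ for each $c>0$, by \eqref{ap}.

Fix $\ep$ and then $\eta$ small. By Lemma \ref{long}, Lemma \ref{rec} applies for all $\lm\ge CK$. Iterating it gives $\Gamma(RK)\ls R^{-2}+o(1)$ as $n\to\infty$, for each fixed large $R$, with a constant independent of $R$.

Let $\lm=RK$ and $w=P_{\le\lm}u$. At time $t_0$ the energy $\int|\nabla w|^2+\frac12\langle G(w),w\rangle$ is $o(\lm^2)$, by the Gagliardo--Nirenberg inequality. By \eqref{err} its variation is $O(\lm^2\Gamma(\lm/128)^2)$. Thus $\|\nabla w\|_{L^\infty L^2}\ls\lm(R^{-2}+o(1))$. Apply \eqref{id2} with $f=g=w$ and $b$ narrow at scale $\lm$, and bound the errors by \eqref{err}. By \eqref{radon} and \eqref{lower},
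\[
K\ls\big\||w|^2\big\|^2_{L^2(I';\dot H^{1/2})}\ls\lm(R^{-2}+o(1))=K(R^{-1}+o(1)).
\]
This is absurd for large $R$.
\end{proof}

\section{The spacetime bound on the waveguide}\label{s4}
The aim here is an $L^4$ bound that is almost linear in the Morawetz action. All solutions are smooth, that is, in $C_tH^\infty$.

\subsection{Approximation by the resonant system}
In a cubic expression $v_1\bar v_2v_3$ with $y$-frequencies $k_1,k_2,k_3$, put $p=k_1-k_2$, $q=k_3-k_2$ and $k_4=k_1-k_2+k_3$. Then
\begin{equation}\label{pq}
k_1^2-k_2^2+k_3^2-k_4^2=-2pq .
\end{equation}
The part of $F$ with $pq=0$ is $G$, acting on Fourier coefficients in $y$.

\begin{lemma}\label{approx}
Given $m,L$, there is $\ep>0$ with the following property. Suppose that $w$ has mass at most $m$ and $x$-frequencies in a disc of radius $\ep$. If $\|w\|_{L^4}\le L$ and $\|\Box w-F(w)\|_{L^{4/3}}\le\ep$, then $\|w\|_{L^4}\le C(m)$, where $C(m)$ does not depend on $L$.
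\end{lemma}
\begin{proof}
Center the disc at $0$ by a Galilean transform. Let $T$ be the trilinear operator in $y$ with symbol $-1_{pq\ne0}/(2pq)$. Its kernel is a product of two bounded sawtooth functions. So $\|T(f_1,f_2,f_3)\|_{L^\infty_y}$ is controlled by the $L^1_y$ norm of any one input times the $L^2_y$ norms of the other two. Write $T=T(w,w,w)$ and $g=(i\p_t+\p_y^2)w$. By \eqref{pq},
\[
\Box T=F(w)-G(w)+\Delta_xT+T(g,w,w)-T(w,g,w)+T(w,w,g).
\]
We have $\rho_w\ls\ep^2m$, and $\Delta_x$ costs $\ep^2$. So the last four terms are $O_{m,L}(\ep^2)$ in $L^{4/3}$, and $T$ is $O_{m,L}(\ep^2)$ in $L^4\cap L^\infty L^2$. By Lemma \ref{str}, $w$ satisfies the integral form of $\Box w=G(w)$ up to $O_{m,L}(\ep)$ in $L^4$.

The flow $e^{it\p_y^2}$ commutes with $G$. Hence Theorem \ref{thres} and stability give $\|w\|_{L^4_{t,x}L^2_y}\le C(m)$. Then $\|G(w)\|_{L^{4/3}}\le C(m)$, and Lemma \ref{str} bounds $\|w\|_{L^4}$.
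\end{proof}

For $d>0$ split $fg=B^\flat(f,g)+B(f,g)$, where $B^\flat$ has symbol $\chi(|\xi-\xi'|/d)$. Both parts are bounded from $L^4\times L^4$ to $L^2$. With the measure $\varpi=\delta_0+\langle h\rangle^{-3}dh$ on $\R^2$, put
\[
\mathcal D_d(I)=\int\|B(\tau_hu,u)\|^2_{L^2(I\times\X)}\,d\varpi(h).
\]

\begin{proposition}\label{cluster}
For each $m$ there are $d,C$ such that every solution of mass at most $m$ satisfies $\|u\|_{L^4(I)}^4\le C(1+\mathcal D_d(I))$.
\end{proposition}
\begin{proof}
Fix a small $\eta_0$. Suppose that $\mathcal D_d(I)\le\kappa$ and $\|u\|^4_{L^4(I)}=n\eta_0^4$. We show that $n\le C(m)$ if $d,\kappa$ are small in terms of $n$; subdividing $I$ then proves the proposition. After $n$ we choose a large integer $R$, and then a small $d_1$. The symbol $o(1)$ refers to $\kappa\to0$ followed by $d\to0$.

Write $u=\sum u_q$ using a smooth partition of the $\xi$-plane into squares $q$ of side $d_1$. Put $a_q=\|u_q\|_{L^4}$. Interpolation gives
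\[
\sum\|f_q\|_{L^4}^4\ls\|f\|_{L^4}^4,\qquad\sum\|f_q\|_{L^{4/3}}^4\ls\|f\|_{L^{4/3}}^4.
\]
For a set $\mathcal S$ of squares let $u_{\mathcal S}=\sum_{q\in\mathcal S}u_q$. Suppose that $\mathcal S,\mathcal S'$ have at most $R^2$ elements, or have complements of that size. Writing the multipliers as convolutions shows that $B(u_{\mathcal S},u_{\mathcal S'})=o(1)$ in $L^2$. The operator $B^\flat$ only couples equal or adjacent squares, written $q\sim q'$, and the outputs are almost orthogonal. Thus, on $I$ and its subintervals,
\begin{equation}\label{diag}
\|u_{\mathcal S}u_{\mathcal S'}\|_{L^2}^2\ls\sum_{q\in\mathcal S,\,q'\in\mathcal S',\,q\sim q'}a_q^2a_{q'}^2+o(1).
\end{equation}
Next, $\||u|^2-\tau_h|u|^2\|_{L^2}^2=2\|u^2\|_{L^2}^2-2\|u\tau_hu\|_{L^2}^2$. Up to a translation, $B^\flat(\tau_hu,u)$ differs from $B^\flat(u,u)$ by $O_n(d|h|)$ in $L^2$. So $\||u|^2-\tau_h|u|^2\|_{L^2}$ is $o(1)$ on average against Schwartz weights in $h$.

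Group the squares into $R\times R$ blocks $Q$. Shift the grid so that the squares within distance $O(d_1)$ of block boundaries satisfy $\sum a_q^4\ls n/R$. Let $\chi_Q$ be the multiplier that gives $u_Q$. Then
\[
\Box u_Q-F(u_Q)=[\chi_Q,|u|^2]u+(|u|^2-|u_Q|^2)u_Q.
\]
The commutator is $o(1)$ in $L^{4/3}$ by the previous paragraph. By \eqref{diag}, $\|u_Q\|_{L^4}\ls_n1$ and $\|u_Q(u-u_Q)\|_{L^2}\ls_nR^{-1/2}+o(1)$. So the error is as small as we like. Lemma \ref{approx}, with $Rd_1$ small, gives $\|u_Q\|_{L^4}\le C(m)$, and the mass of $u_Q$ is almost constant in time.

Call $Q$ heavy if $u_Q$ has initial mass at least $\eta_0^{12}/m$. There are at most $C(m)$ heavy blocks. Split $I$ into $n$ intervals with $\|u\|_{L^4}=\eta_0$. On each, Duhamel's formula shows that the interior squares of the other blocks satisfy
\[
\sum a_q^4\ls\sum\|u_q(t_i)\|_2^4+\|F(u)\|_{L^{4/3}}^4\ls\eta_0^{12},
\]
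where $t_i$ is an endpoint. Apply \eqref{diag} to $u^2$ on each interval, absorb $\eta_0^{12}$ and sum. We get
\[
n\eta_0^4\ls\sum_{Q\text{ heavy}}\|u_Q\|^4_{L^4}+n/R+o(1)\le C(m).\qedhere
\]
\end{proof}

\subsection{The bootstrap assumption}
From now on $1/2<s<1$, and constants may depend on $s$ and on a bound for $\|u_0\|_{H^s}$. For a large dyadic $N$ put
\[
E=C_0N^{2-2s},\qquad K=E^{1/2},\qquad m_M=EM^{-2}\max(1,M/N)^{2-2s}.
\]
On a compact interval $J\ni0$ we assume that
\begin{equation}\label{boot}
\mathcal E(P_{\le N}u)\le E,\qquad\|u_M\|_2^2\le m_M\quad(M\ge N/2).
\end{equation}
If $C_0$ is large, both bounds hold at $t=0$ with an extra factor $1/4$. Here we use $\|f\|_4^4\ls\|f\|_{H^{1/2}}^2\|f\|_{H^1}^2$. Under \eqref{boot}, $\|u_M\|_2^2\ls m_M$ for all $M$, and $\|P_{\le N}u\|_\infty^2\ls NE$. Note that $\sum_{M\gtrsim N}(Mm_M)^{1/2}\ls(E/N)^{1/2}$, because $s>1/2$.

Let $\theta>0$ be a small parameter, fixed before $N$. We write $A\la B$ if $A\ls_\theta N^{C\theta}B$ with an absolute $C$. A quantity is \emph{polynomial} if it is $O(N^C)$ with $C=C(s)$.

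Take $\Lambda$ a large power of $N$ in \eqref{Zb}. Then \eqref{loc} and a continuity argument give $C_1=C_1(s)$ such that
\begin{equation}\label{base}
\|u\|_{L^4(I)}^4\le N^{-C_1}\ \Longrightarrow\ Z(u;I)\ls N^{-1},\quad\|u_M\|_{V^2_\Delta(I)}^2\ls m_M.
\end{equation}
For small $\ep$ we have $\|u\|^2_{H^{1/2+\ep}}\la K$. Hence $|\int Aj_u\,dx_1|\la K$ whenever $A(x_1)$ has supremum and variation $O(1)$. Letting $b$ tend to a point mass in \eqref{id2}, we get on $J$, for all $h$ and all directions,
\begin{equation}\label{mor}
\|\p_1(\tau_hu\otimes\bar u)\|_{L^2}^2+\int r_{\tau_hu}|u|^4\la K .
\end{equation}

\begin{proposition}[$L^4$ estimate]\label{L4}
Under \eqref{boot}, $\|u\|^4_{L^4(J\times\X)}\la K$. Consequently $Z(u;J)$ is polynomial.
\end{proposition}
\begin{proof}
Fix $d$ from Proposition \ref{cluster}, and $h\in\R^2$. Let $\Theta=u(z)u(z')$ and $D=-i(\nabla_z-\nabla_{z'})$. We must bound the trace of $(1-\chi(|D_x|/d))\Theta$ on $z-z'=(h,0)$. Pointwise in $x_1$,
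\[
\|\p_1f\otimes g-f\otimes\p_1g\|^2=\|\p_1(f\otimes\bar g)\|^2-\p_1r_f\,\p_1r_g.
\]
So \eqref{mor} and \eqref{radon} bound the integral of $|D_1\Theta|^2$ over time and any hyperplane $x_1-x_1'=c$ by $\la K$.

Let $\Theta'$ be a piece of $\Theta$ with $|D_x|\sim\lm\gtrsim d$. We take it to have either $|D_y|\ls\lm+1$, or $\pm D_y\sim l$ for a dyadic $l\gg\lm+1$. Let $\|\cdot\|_\beta$ be the $L^2$ norm in all variables with weight $\beta=\lm^2\langle\lm(x-x'-h)\rangle^{-4}$. The hyperplane bound gives
\[
\|\Theta'\|_\beta^2+\lm^{-2}\|D_x\Theta'\|_\beta^2\la K/\lm.
\]
In the first case, Bernstein's inequality in $z-z'$ bounds the squared trace by $\la K$.

In the second case take a real trigonometric polynomial $g(y-y')$ of degree at most $l/10$, with $\int g^2=1$ and $g(0)^2\sim l$. Let $\varsigma$ be a bounded periodic primitive of $g^2-1/2\pi$. Then
\[
\frac d{dt}\int\beta\varsigma|\Theta'|^2=2\int\beta\varsigma'\re(\bar\Theta'D_y\Theta')+2\int\varsigma\nabla\beta\cdot\re(\bar\Theta'D_x\Theta')+\text{source}.
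\]
The term with $g^2$ has one sign and size $l\|g\Theta'\|_\beta^2$. The rest of the first two terms contributes $\la(l+\lm^2)K/\lm$. The boundary values are $\ls\lm^2\|\Theta'\|_2^2\la\lm K$. The source comes from $(|u(z)|^2+|u(z')|^2)\Theta$. By Young's inequality it is bounded by averages of translates of $\iint\beta|u(z)|^4|u(z')|^2$ and of its mirror image, which are $\la\lm K$ by \eqref{mor}. Hence $\|g\Theta'\|_\beta^2\la K$. Since $g(0)^2\sim l$, Bernstein's inequality again bounds the squared trace by $\la K$.

For polynomial $\Lambda$, there are $O(\log^2N)$ pieces with $|D|\ls\Lambda$. The remaining part has trace $\ls\|P_{>c\Lambda}u\|_{L^4}\|u\|_{L^4}$. Split $J$ into $O(1+N^{C_1}\|u\|_{L^4}^4)$ intervals as in \eqref{base}. If $\Lambda$ is a large power of $N$, this gives $\|P_{>c\Lambda}u\|^4_{L^4}\ls N^{-2}(1+\|u\|_{L^4}^4)$. Thus $\mathcal D_d(J)\la K+N^{-1}\|u\|_{L^4}^4$, and Proposition \ref{cluster} applies. The last assertion follows from \eqref{base}.
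\end{proof}

\section{Linear estimates}\label{s5}
We now introduce the modified linear flow and estimate it on all of $J$. Put $\delta=(2s-1)/20$, so that $E\sim N^{1-20\delta}$, and let $\theta\ll\delta$. Set
\[
\nu=KN^{3\delta},\qquad\sigma=KN^{4\delta},\qquad\mu=KN^{5\delta},\qquad\eta=N^{-\delta/2}.
\]
Then $\mu^2\sim N^{1-10\delta}$. Define
\[
v=P^x_{\le\mu}u,\qquad\V=2P^x_{\le\nu}\av|v|^2.
\]
Let $U(t)$ be the flow of $\Box\psi=\V\psi$. It is unitary and commutes with multipliers in $y$. We have $|\V|\ls\nu^2$. By \eqref{mor}, \eqref{radon} and Proposition \ref{L4},
\begin{equation}\label{V}
\|\av|v|^2\|^2_{L^2_tH^{1/2}_x}\la K.
\end{equation}

Two remarks will be used repeatedly. First, each $L^2_t$ estimate for waves below has a crude counterpart on $U^4$ with a polynomial constant. This follows from H\"older's and Bernstein's inequalities, the proof of \eqref{crude}, and Proposition \ref{L4}. By (V2) these estimates extend to $V^2$ with a logarithmic loss.

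Second, suppose that $\|W\|_{L^\infty L^1}\le A$, and that $1/A$ and $\|W\|_{L^2}$ are polynomial. Interpolation gives $\|W\|_{L^p_tL^{p'}}\la A$ for $p$ large. If $W=W(t,x)$ and $\psi$ is a free wave, the Strichartz estimates on $\R^2$ then give
\begin{equation}\label{smallmass}
\int|W|\rho_\psi\la A .
\end{equation}

\begin{lemma}\label{free}
Let $\psi$ be a free wave.
\begin{enumerate}
\item[(i)] If $|\xi_1|\sim\lm\ge K$ on the spectrum of $\psi$, and $w$ is a copy of $u$ with $x$-frequency $\ll\lm$, then $\iint r_\psi r_w\,dx_1dt\la1/\lm$.
\item[(ii)] If $\psi$ has $x$-frequency $\gtrsim\sigma$, then $\int\rho_\psi\rho_{\tau_hu}\la N^{-\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{id2}, $\|\p_1(\psi\otimes\tau_h\bar u)\|^2_{L^2}\la\lm$ for all $h$. The same then holds for $w$, and $\psi\otimes\bar w$ has $x_1$-frequency $\sim\lm$. This proves (i). For (ii), split $\psi$ dyadically and into sectors. By (i) and Bernstein's inequality in $x_2$, the part $P^x_{\le\nu}u$ contributes $\la\nu/\sigma$. The rest of $u$ has mass $O(E/\nu^2)$, and \eqref{smallmass} applies.
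\end{proof}

\begin{lemma}[Estimates for the modified flow]\label{U}
Let $\psi$ be a $U$-wave and $\psi_\lm=P^x_{\le\lm}\psi$. Then $\|P^x_{>\lm}\psi\|_{V^2_\Delta}\ls1$ for $\lm\gtrsim\sigma$. For $\sigma\le\lm\le4\mu$,
\begin{gather}
\|\psi_\lm\|_{L^4}^4\la K\lm,\qquad\|\rho_{\psi_\lm}\|^2_{L^2H^{1/2}}\la\lm,\label{U1}\\
\|\p_1(\psi_\lm\otimes\tau_h\bar u)\|_{L^2}^2\la\lm,\qquad\int\rho_{\psi_\lm}\|\tau_hu\|_{L^4_y}^4\,dx\,dt\la\lm^2.\label{U2}
\end{gather}
\end{lemma}
\begin{proof}
Split $J$ into $\la K$ intervals on which $\|\V\|_{L^2}$ is small. On each, $\|\psi\|_{V^2_\Delta}\ls1$ by the $L^4_{t,x}L^2_y$ Strichartz estimate. This gives $\|\rho_\psi\|_{L^2}^2\la K$ and the first bound in \eqref{U1}. It also shows that $\gamma(\lm)=\|P^x_{>\lm}\psi\|_{V^2_\Delta(J)}$ is polynomial. Since $\V$ has frequency $O(\nu)$, (V3) and Lemma \ref{free}(ii) give $\gamma(\lm)\ls1+\eta\gamma(\lm/4)$ for $\lm\gtrsim\sigma$. After a bounded number of iterations, $\gamma(\lm)\ls1$.

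Apply \eqref{id2} with $f=\psi_\lm$, with $g=\psi_\lm$ or $g=u$, and with $b$ narrow at scale $\lm$. The boundary values are $\la\lm$. The error $e_f=[P^x_{\le\lm},\V]\psi$ has $x$-frequency $\sim\lm$ and involves only frequencies $\sim\lm$ of $\psi$. As the weights are narrow, it is paired only with frequencies $\sim\lm$ of $\psi_\lm$. So it contributes $\la\lm$, by Lemma \ref{free}(ii) and the bound on $\gamma$. The weight $a*r_g$ has bounded variation. Hence, by \eqref{V},
\[
\Big|\int(a*r_g)\rho_{\psi_\lm}\p_1\V\Big|\ls\|\rho_{\psi_\lm}\|_{L^2H^{1/2}}\|\V\|_{L^2H^{1/2+\theta}}\la K^{1/2}\|\rho_{\psi_\lm}\|_{L^2H^{1/2}}.
\]
For $g=\psi_\lm$, \eqref{radon} now gives $\|\rho_{\psi_\lm}\|_{L^2H^{1/2}}^2\la\lm+K^{1/2}\|\rho_{\psi_\lm}\|_{L^2H^{1/2}}$, which completes \eqref{U1}. For $g=u$ we obtain the first bound in \eqref{U2}, and also $\int r_{\psi_\lm}|\tau_hu|^4\la\lm$. Finally $\rho_{\psi_\lm}\ls\lm r_{\psi_\lm}$ by Bernstein's inequality.
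\end{proof}

\begin{lemma}[Averaging in $y$]\label{avg}
Let $f$ have $x$-frequency $O(\lm)$ and $y$-frequency in $[M/2,2M]$. Let $w$ have $x$-frequency $O(\lm')$ and $y$-frequency at most $M/10$. Then, with a supremum over translates of $f$ on the right,
\[
\|fw\|_{L^2}^2\ls\Big(1+\frac{\lm\lm'}M\Big)\int\rho_f\rho_w+\frac1M\Big(\sup_t\int\rho_f\rho_w\,dx+\int\rho_f\|w\Box w\|_{L^1_y}+\int\rho_w(\rho_f\rho_{\Box f})^{1/2}\Big).
\]
\end{lemma}
\begin{proof}
We may assume that the $y$-frequencies of $f$ are positive. Differentiate in time
\[
\iiint\varsigma(y-y')|f(x,y)|^2|w(x,y')|^2\,dy\,dy'\,dx,
\]
where $\varsigma$ is the sawtooth with $\varsigma'=\delta_0-1/2\pi$. The point mass gives $2\im\langle\p_y(f\bar w),f\bar w\rangle\gtrsim M\|fw\|_2^2$. The constant gives $O(M\int\rho_f\rho_w)$. After an integration by parts, the flux in $x$ is $\ls\int(\rho_f\rho_{\nabla_xf}\rho_w\rho_{\nabla_xw})^{1/2}$. The other terms are the boundary values and the sources.
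\end{proof}

\begin{lemma}[Slabs]\label{slab}
Let $\vartheta\in\R^2$, $|\vartheta|\ls1$ and $l\ge1$. If a free wave $\psi$ has spectrum in $\{|k+\vartheta\cdot\xi-c|\le l\}$, then $\||\psi|^2\|_{L^{p'}_tL^p_z}\ls_pl$ for $1<p<\infty$.
\end{lemma}
\begin{proof}
By the usual $TT^*$ argument \cite{KT}, it suffices to bound the kernel of $e^{it\Delta}\chi((k+\vartheta\cdot\xi-c)/l)$ by $O(l/|t|)$.

Let $|t|\ge l^{-2}$. Write $\chi$ as a Fourier integral and integrate in $\xi$. The kernel is at most
\[
C|t|^{-1}\sum_k\big|\tilde\chi\big((k+\vartheta\cdot x/2t-c)/l\big)\big|,
\]
where $\tilde\chi$ is the one-dimensional free evolution of $\chi$ for a time $O(|\vartheta|^2/l^2|t|)=O(1)$. The sum is $O(l)$.

Let $|t|\le l^{-2}$. The kernel is the periodization of its analogue on $\R^3$. That analogue is the product of a two-dimensional Schr\"odinger kernel and a function $O(l\langle l(z\cdot\omega-c')\rangle^{-2})$, where $\omega$ is the unit normal to the slab. The $y$-component of $\omega$ is $\gtrsim1$, so the periodization is $O(l/|t|)$.
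\end{proof}

\begin{proposition}\label{ydom}
Let $L\le N$ with $L\sim N$, and let $M\ge100L$. Let $\psi$ be a free wave with $y$-frequency in $[M/2,2M]$ and $x$-frequency between $\sigma$ and $O(N)$. Then $\|\psi P_{\le L}u\|_{L^2}^2\la N^{-\delta}$.
\end{proposition}
\begin{proof}
For copies $g,g'$ of frequency $O(N)$ of $u$ and $F(u)$ respectively, we have at each time
\begin{equation}\label{pot}
\|gg'\|_1\ls E+(NE)^{1/2}\|P_{>N}u\|_3^3\ls E.
\end{equation}
The $L^2_{t,z}$ norm of $gg'$ is polynomial, by Bernstein's inequality and Proposition \ref{L4}.

First let $w$ be the part of $u$ with frequency $O(\nu)$, and let $\psi$ have $x$-frequency $\sim\lm$. Lemma \ref{free}(i) gives $\int\rho_\psi\rho_w\la\nu/\lm$. By Lemma \ref{avg}, \eqref{pot} and \eqref{smallmass},
\[
\|\psi w\|^2_{L^2}\la\nu/\lm+(\nu^2+E)/M\ls N^{-\delta}.
\]
There are $O(\log N)$ values of $\lm$.

Next let $\nu\ls L'\le L$ and $W=|u_{L'}|^2$. We have $\|W\|_1\ls E/L'^2$, and $\|\p_tW\|_1\ls E$ by \eqref{pot}. Extend $W$ beyond $J$ by letting it decrease linearly to zero in unit time. By orthogonality we may assume that $\psi$ has spectrum in a cube of side $L'$, with center $\zeta_0$. Decompose $W$ into pieces $W_\tau$ with dyadic time frequency $\tau$, between $\tau_0=\max(M,L'^2)$ and $ML'$. The first piece includes all lower time frequencies and the last all higher ones.

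On the cube, $|\zeta|^2-|\zeta'|^2=2\zeta_0\cdot(\zeta-\zeta')+O(L'^2)$. So if we cut $\psi$ into slabs of thickness $\tau/M$ normal to $\zeta_0$, then $W_\tau$ only couples nearby slabs. For the last piece $O(1)$ slabs cover the cube. By Lemma \ref{slab}, with $p$ large,
\[
\int W|\psi|^2\ls\sum_\tau\frac\tau M\|W_\tau\|_{L^pL^{p'}}\la\frac{\tau_0}M\frac E{L'^2}+\sum_\tau\frac\tau M\frac E\tau\la\frac E{\nu^2}+\frac EM.
\]
Summing over $L'$ finishes the proof.
\end{proof}

\section{Nonlinear estimates}\label{s6}
This section carries out one step of the induction. We work on an interval $I\subset J$, with a dyadic threshold $H\sim N$. We assume that for all $M\ge H$, all $U$-waves $\psi$ and all $h$,
\begin{equation}\label{hyp}
\|u_M\|^2_{V^2_U(I)}\la m_M,\qquad\|P^x_{>\sigma}P_M\psi\cdot\tau_hu\|^2_{L^2(I\times\X)}\la\eta.
\end{equation}
Write $m=m_N=E/N^2$. Since $K\mu\le N$, Lemmas \ref{str} and \ref{U} give, for $M\ge H$ and $L\geq H$,
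\begin{equation}\label{hi4}
\|u_M\|_{L^4}^4\la Mm_M^2,\qquad\|P^x_{\le\mu}u_M\|_{L^4}^4\la K\mu m_M^2,\qquad\|P_{>L}u\|_{L^4}^4\la Nm^2.
\end{equation}

\subsection{Interactions with a large $x$-frequency}
\begin{lemma}\label{fast}
Let $f_i$ be a copy of $P_{M_i}\psi_i$, where $M_i\ge2^8H$ and $\|\psi_i\|_{V^2_U}\le1$, for $i=1,2$. Let $g_1,g_2$ be copies of $u$, and let $|A|\ls1$ have $x$-frequency at most $\mu/10$. If one of $f_1,f_2,g_1,g_2$ has $x$-frequency at least $\mu$, then $|\int Af_1f_2g_1g_2|\la\eta$. Any factors may be conjugated.
\end{lemma}
\begin{proof}
We first show that for a $U$-wave $\psi$ and $M\ge2^8H$, the function $f=P^x_{\le\sigma}P_M\psi$ satisfies
\begin{equation}\label{hit}
\|f\cdot\tau_hP^x_{>\mu/10}u\|_{L^2}^2\la\eta.
\end{equation}
By \eqref{U1} and \eqref{hi4}, the part $P_{>H}u$ contributes $\la(K\sigma Nm^2)^{1/2}\le E/N$. Split the rest into $O(\log N)$ pieces $w$, each with $|\xi_1|\sim|\xi|\sim\lm'\gtrsim\mu$ in suitable coordinates.

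Note that $f=P^x_{\le\sigma}P^y_M\psi$, and that $P^y_M\psi$ evolves by $U$. By \eqref{U2} and Bernstein's inequality in $x_2$, $\int\rho_f\rho_w\la\sigma^2/\lm'^2$. The same holds with $4\sigma$ in place of $\sigma$. Apply Lemma \ref{avg}. The term with $\Box f$ is harmless because $|\V|\ls\nu^2\le M$. The boundary term is $O(\sigma^2/M)$, and the term with $\Box w$ is $\la\sigma^2/M$ by \eqref{U2}. So $\|fw\|_{L^2}^2\la\sigma^2/\mu^2+\sigma^2/N$, which proves \eqref{hit}.

Now split each $f_i$ at $x$-frequency $\sigma$ and each $g_i$ at $x$-frequency $\mu/10$, and call the upper parts fast. The $x$-frequencies must sum to zero, so a nonzero term has at least two fast factors. We can then pair each $f_i$ with one $g_j$ so that each pair contains a fast factor. Apply \eqref{hyp} or \eqref{hit} to each pair.
\end{proof}

\subsection{The normal form}
Put
\[
\mathcal N(v_1,v_2,v_3)=v_1\bar v_2v_3-\av(v_1\bar v_2)v_3-v_1\av(\bar v_2v_3).
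\]
A \emph{$y$-copy} is a copy that uses only translations in $y$.

\begin{lemma}\label{nf}
Let $v_1,v_2,v_3$ be $y$-copies of $v$, let $M\ge2^{10}H$, and let $\|\psi\|_{V^2_U}\le1$. Let $A(t,x)$ satisfy $|A|\ls1$ and $\sup_h\int|\p_tA|\rho_{\tau_hv}\la1$. Then
\[
\Big|\int A\,\mathcal N(v_1,v_2,v_3)\,\overline{P^x_{\le\mu}P^y_M\psi}\Big|\la\eta\,m_M^{1/2}.
\]
\end{lemma}
\begin{proof}
The symbol of $\mathcal N$ is $1-1_{p=0}-1_{q=0}$. Its part with $|p|,|q|\ls H$ has a kernel of bounded total variation, and there all inputs have $y$-frequency $\sim M$. By \eqref{U1} and \eqref{hi4}, this part contributes $\la K\mu m_M^{3/2}\le(E/N)m_M^{1/2}$.

In the rest $pq\ne0$. Localize smoothly to $|p|\sim\alpha$ and $|q|\sim\beta$. By symmetry we may assume that $\alpha\le\beta$, and then $\beta>H$. We single out one input $\phi$ and call the other two $g_1,g_2$.
\begin{itemize}
\item If $\alpha\le M/64$, then $v_3$ has $y$-frequency $\sim M$. Take $\phi=v_3$, $M'=M$ and $\gamma=\alpha$.
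\item Otherwise, some input has $y$-frequency $\gtrsim M$. Expand it dyadically, and let $\phi$ be its piece at $y$-frequency $M'$. Then $M\ls M'\ls\beta$. Take $\gamma=M'$.
\end{itemize}
In both cases $\phi=P^x_{\le\mu}\Phi$ with $\|\Phi\|^2_{V^2_U}\la m_{M'}$, by \eqref{hyp}. Normalize $\Phi$, and write $f=P^x_{\le\mu}P^y_M\psi$. At each $(t,x)$, the $y$-integral is bounded by
\begin{equation}\label{pw}
(\rho_\phi\rho_f)^{1/2}\min\big(\gamma\|g_1g_2\|_{L^1_y},\ \gamma^{1/2}\|g_1g_2\|_{L^2_y}\big),
\end{equation}
up to translations. This is Bernstein's inequality in $y$. It is applied to $g_1\bar g_2$ in the first case, and to $\phi$ and $f$ in the second.

Let $\lm=\alpha\beta$, and split $\Phi$ and $\psi$ by (V4). For a term containing $\Phi^\sharp$ or $\psi^\sharp$, use the second bound in \eqref{pw}, Cauchy--Schwarz and \eqref{U2}. It is $\la(\gamma\mu^2/\lm)^{1/2}$.

In the remaining term we integrate by parts in time. By \eqref{pq} the resonance function is $-2pq+\Xi$, where
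\[
\Xi=|\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi_4|^2=O(\mu^2).
\]
Since $\mu^2\ll\lm$, we may expand its inverse in powers of $\Xi/pq$. This shows that the form with the inverse inserted obeys \eqref{pw} with an extra factor $1/\lm$, after averaging over translations in $x$. We get four kinds of terms.

(a) Boundary terms, and the term with $\p_tA$. Here we use the first bound in \eqref{pw}, with $\|g_1g_2\|_{L^1_y}$ controlled by $\rho_v$ and with $\rho_\phi,\rho_f\ls\mu^2$. They are $\la\gamma\mu^2/\lm$.

(b) Terms with $\Box g_i$, which is a copy of $F(u)$. Then $\|g_j\Box g_i\|_{L^1_y}$ is at most an average of translates of $\|u\|_{L^4_y}^4$. By \eqref{U2} they are $\la\gamma\mu^2/\lm$.

(c) Terms with $\V\Phi^\flat$ or $\V\psi^\flat$. Only $x$-frequencies up to $4\mu$ of $\Phi^\flat$ and $\psi^\flat$ enter. Since $\rho_u^2\ls\|u\|_{L^4_y}^4$, they are bounded as in (b).

(d) Terms with $(\Box-\V)\Phi^\flat$ or $(\Box-\V)\psi^\flat$, whose $L^2$ norms are $O(\lm^{1/2})$. The second bound in \eqref{pw} and \eqref{U2} give $\la(\gamma\mu^2/\lm)^{1/2}$.

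In both cases $\gamma/\lm\ls1/N$, and $\sum_{\alpha,\beta}(\gamma/\lm)^{1/2}\ls N^{-1/2}\log N$ for each $M'$. Also $\sum_{M'\gtrsim M}m_{M'}^{1/2}\ls m_M^{1/2}$. As $(\mu^2/N)^{1/2}\le\eta$, the lemma follows.
\end{proof}

\begin{proposition}[High frequencies follow $U$]\label{duh}
For $M\ge2^{20}H$ and $t_0\in I$,
\[
\|u_M-U(t)U(t_0)^{-1}u_M(t_0)\|_{V^2_U(I)}\la\eta\,m_M^{1/2}.
\]
\end{proposition}
\begin{proof}
By (V3) we must bound $\int(P_MF(u)-\V u_M)\bar\psi$ for $\|\psi\|_{V^2_U}\le1$. Write $P=P^x_{\le\mu}$. Replace $\int F(u)\overline{P_M\psi}$ by $\int F(v)\overline{PP_M\psi}$. Each term of the difference has a factor of $x$-frequency at least $\mu$, and an input of frequency $\gtrsim M$. So Lemma \ref{fast} applies to it.

Next, $F(v)=2\av(|v|^2)v+\mathcal N(v,v,v)$, and Lemma \ref{nf} handles $\mathcal N$. What remains is
\[
2\int\big(P^x_{>\nu}\av|v|^2\big)Pu_M\overline{P\psi}-\int\V\big(u_M\bar\psi-Pu_M\overline{P\psi}\big).
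\]
In the second integral both waves have $x$-frequency $\gtrsim\mu$. It is $\la N^{-\delta}m_M^{1/2}$ by Lemmas \ref{free}(ii) and \ref{U}. Polarizing \eqref{U1} gives $\|\av(P\psi_1\overline{P\psi_2})\|_{L^2H^{1/2}}\la\mu^{1/2}$ for $U$-waves, and hence on $V^2_U\times V^2_U$. By \eqref{V}, the first integral is $\la(K\mu/\nu^2)^{1/2}m_M^{1/2}=\eta m_M^{1/2}$.
\end{proof}

\subsection{The local energy law}
Let $L$ be dyadic with $2^{20}H\le L\le N$. Put $w=P_{\le L}u$, $\RR=\Box w-F(w)$ and $e=|\nabla w|^2+\frac12|w|^4$. Then $\int e\,dz\ls E$, and
\begin{equation}\label{elaw}
\p_te=2\nabla\cdot\re(\bar w_t\nabla w)+2\Sigma,\qquad\Sigma=\im\big(\overline{(F(w)-\Delta w)}\,\RR\big).
\end{equation}

\begin{proposition}\label{source}
We have $\|\RR\|_{L^2}^2\la\eta E$. If $A(t,x_1)$ is real, narrow at scale $L$, and as in Lemma \ref{nf}, then
\[
\Big|\int A\Sigma\Big|\la\eta E+E\,\mathcal S(A),\qquad\mathcal S(A)=\sup_h\int|\p_1A|\,\tau_h(e+|w|^2).
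\]
\end{proposition}
\begin{proof}
Let $u_\pm$ be as in Lemma \ref{two}. Split $u_+$ dyadically, and at $x$-frequency $\sigma$. For the lower part use Bernstein's inequality in $y$ and \eqref{U2}. For the upper part use \eqref{hyp} and $\|u_-\|_\infty^2\ls NE$. This gives
\[
\|u_-^2u_+\|_{L^2}^2\la N\sigma^2m+NE\eta m\ls\eta E.
\]
By \eqref{hi4} and Bernstein's inequality,
\[
NE\|u_+\|_{L^4}^4+\|P_{\le L}(|u_+|^2u_+)\|_{L^2}^2\la N^2Em^2+N^4m^3\ls\eta E.
\]
These bounds hold for copies, so $\|\RR\|^2_{L^2}+\|F(w)-F(u_-)\|^2_{L^2}\la\eta E$. They also bound $\int A\overline{F(u_-)}\RR$, in which $\RR$ can be replaced by $\RR_2$. This disposes of the term with $F(w)$ in $\Sigma$.

It remains to treat
\[
Q_A(u)=\im\int A\,\overline{\Delta P_{\le L}u}\,\big(P_{\le L}F(u)-F(P_{\le L}u)\big).
\]
By Lemma \ref{two}, this is $L^2$ times a sum of averages of integrals of $A$ against two translates of $u_+$ and two of $u$. Write $A=A'+A''$ with $A'=P^x_{\le\mu/20}A$.

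\emph{The weight $A''$.} It suffices to bound $\int|A''||u_+|^2|u|^2$, with translates. Replacing $u$ by $u_+$ gives $\la Nm^2$. Replacing $u_+$ by $P^x_{>\sigma}u_+$ gives $\la\eta m$. In the remaining term, $u$ is replaced by $u_-$ and $u_+$ by $P^x_{\le\sigma}u_+$. We use three facts:
\begin{itemize}
\item $|A''|$ is at most $C/\mu$ times an average of translates of $|\p_1A|$;
\item $r_{P^x_{\le\sigma}u_+}\ls\sigma m$, by Bernstein's inequality;
\item the logarithmic Sobolev inequality on $\R\times\T$, valid for $g$ of frequency $O(N)$:
\end{itemize}
\begin{equation}\label{sob}
\sup_{x_2,y}|g|^2\ls\log N\iint(|g|^2+|\nabla g|^2)\,dx_2dy .
\end{equation}
So that term is $\la m\mathcal S(A)$. Since $L^2m\le E$, the weight $A''$ is acceptable.

\emph{The weight $A'$.} By Lemma \ref{fast}, $|Q_{A'}(u)-Q_{A'}(v)|\la L^2\eta m$. In $Q_{A'}(v)$ the projections $P_{\le L}$ act in $y$ only. By Lemma \ref{two} and \eqref{hi4}, the part with $\Delta_x$ is $\la\mu^2(K\mu)^{1/2}mK^{1/2}\le\eta E$.

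The part with $\p_y^2$ is the imaginary part of a quartic form whose symbol is real. It is a difference of two products of multipliers in $k_1,\dots,k_4$, of size $L^2$. The terms with $p=0$ or $q=0$ are real, so we may replace the cubic product by $\mathcal N$. The form vanishes when all four factors are $P^y_{\le L/128}v$. Expanding, we may therefore assume that one factor is $P^y_Mv$ with $M\gtrsim L$, and by symmetry that it is the fourth. Lemma \ref{nf} and \eqref{hyp} bound the total by $L^2\eta\sum_{M\gtrsim L}m_M\ls\eta E$.
\end{proof}

\begin{proposition}[Improved bilinear estimate]\label{newbil}
There is an absolute power of two $C_2\ge2^{22}$ such that, if $H\le N/C_2$ and $M\ge C_2H$, then $\|P^x_{>\sigma}P_M\psi\cdot\tau_hu\|^2_{L^2(I\times\X)}\la N^{-\delta}$ for every $U$-wave $\psi$.
\end{proposition}
\begin{proof}
Take $L=2^{20}H$. By Lemma \ref{U}, $P^x_{>\sigma}P_M\psi$ is bounded in $V^2_\Delta$. By \eqref{crude} and \eqref{hi4}, the part $P_{>L}u$ contributes $\la E/N$. For $w=P_{\le L}u$ it suffices, by (V2), to consider free waves. Let $C$ be a large absolute constant. The $x$-frequencies below $CL$ are covered by Proposition \ref{ydom} if $C_2$ is large. So let $\psi$ be a free wave with $\xi_1\sim|\xi|\sim\lm\ge CL$. We prove that $\|\psi w\|_{L^2}^2\la E/\lm$, which can be summed over $\lm$.

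Let $b$ be narrow at scale $L$, and put
\[
\tilde r=b*r_\psi,\qquad A(t,x_1)=\int_{x_1}^\infty\tilde r,\qquad S=\sup_h\int\tilde r\,\tau_he.
\]
Then $0\le A\le1$ and $\tilde r\ls L$. Since $b$ is the square of a band-limited function, Plancherel's theorem gives $\p_tA=b*j_\psi\sim\lm\tilde r$ pointwise. By Lemma \ref{free}(i), $A$ satisfies the hypothesis of Lemma \ref{nf}, and $\mathcal S(A)\la S+1/\lm$.

Integrate \eqref{elaw} against translates of $A$. In the flux we use $|w_t|\le|\Delta w|+|w|^3+|\RR|$ and $\|w\|_\infty\le L$. Proposition \ref{source} gives
\[
\lm S\ls E+LS+(LS)^{1/2}\|\RR\|_{L^2}+N^{O(\theta)}(\eta E+ES+E/\lm).
\]
The terms with $S$ on the right are absorbed, because $\lm\ge CL$ and $E\sim N^{1-20\delta}$. Hence $S\la E/\lm$. Now apply \eqref{sob} to $w$, and use Lemma \ref{free}(i) for its mass term. As $w$ has frequency $O(L)$, we may replace $r_\psi$ by translates of $\tilde r$. This gives $\|\psi w\|_{L^2}^2\la S+1/\lm\la E/\lm$.
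\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}
We now run the induction, close the bootstrap, and pass to rough data. Fix $\theta$ so small that every factor $N^{O(\theta)}$ above is at most $N^{\delta/10}$. Put $j_*=\lceil(C_1+1)/\theta\rceil$ and $H_j=C_2^{\,j-j_*-1}N$.

\begin{proposition}\label{ind}
Assume \eqref{boot}, with $N$ large. Let $0\le j\le j_*$, and let $I\subset J$ satisfy $\|u\|_{L^4(I)}^4\le N^{-C_1+j\theta}$. Then for $M\ge H_j$ and all $U$-waves $\psi$,
\[
\|u_M\|^2_{V^2_U(I)}\ls m_M,\qquad\sup_h\|P^x_{>\sigma}P_M\psi\cdot\tau_hu\|^2_{L^2(I\times\X)}\le\eta,
\]
with a constant independent of $j$.
\end{proposition}
\begin{proof}
If $j=0$, then $\|\V\|_{L^2(I)}$ is small, so $U$-waves are bounded in $V^2_\Delta(I)$. Both bounds follow from \eqref{base}, \eqref{crude} and (V3).

An interval at level $j+1$ is a union of $O(N^\theta)$ intervals at level $j$. So \eqref{hyp} holds on it with $H=H_j$. Proposition \ref{duh} gives the first bound for $M\ge H_{j+1}$, because $\|u_M(t_0)\|_2^2\ls m_M$. Proposition \ref{newbil} gives the second.
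\end{proof}

By Proposition \ref{L4}, $\|u\|^4_{L^4(J)}\le N$. So $J$ itself is an interval at level $j_*$, and \eqref{hyp} holds on $J$ with $H=N/C_2$. Apply Proposition \ref{duh}, and Proposition \ref{source} with $L=N$ and $A=1$. For $t\in J$ and $M\ge N/2$ we get
\[
\big|\|u_M(t)\|_2-\|u_M(0)\|_2\big|\la\eta\,m_M^{1/2},\qquad\big|\mathcal E(P_{\le N}u(t))-\mathcal E(P_{\le N}u_0)\big|\la\eta E.
\]
For one sufficiently large $N=N(s,\|u_0\|_{H^s})$, this strictly improves \eqref{boot}. By continuity, \eqref{boot} holds on every compact subinterval of the lifespan of a smooth solution.

By Proposition \ref{L4} and \eqref{base}, each such subinterval splits into at most $C(s,\|u_0\|_{H^s})$ intervals on which $Z\ls N^{-1}$. Lemma \ref{lwp} now shows that smooth solutions are global, and that
\[
\|u\|_{Y^s(\R)}+\|u\|_{L^4(\R\times\X)}\le C(s,\|u_0\|_{H^s}).
\]
For $s\ge1$ the same bound follows by running the argument with exponent $3/4$ and using the last assertion of Lemma \ref{lwp}.

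For general $u_0\in H^s$, approximate by smooth data. Continuous dependence and the uniform $H^s$ bound give a global solution, which inherits the estimate above. Finally, $V^2$ functions have limits at $\pm\infty$, so each $e^{-it\Delta}u_M(t)$ converges in $L^2$. The $Y^s$ bound and dominated convergence in $M$ show that $e^{-it\Delta}u(t)$ converges in $H^s$ as $t\to\pm\infty$. This proves Theorem \ref{main}.\qed

\end{document}
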